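\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Problem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathscr E}
\newcommand{\Pk}{\mathcal P}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}

\title[Many minimal spheres and disks in ellipsoids]{Existence of many minimal spheres and free boundary minimal disks in ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of non-congruent embedded minimal spheres in an ellipsoid in $\R^4$ tends to infinity as one semi-axis grows, without assuming rotational symmetry. The same holds for free boundary minimal disks in ellipsoids in $\R^3$, and for every smooth, positively curved convex body stretched in one direction. The proof applies relative min-max theory to stacks of cross-sections joined by necks.
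\end{abstract}

\maketitle

\section{Introduction}

In 1987, S.-T. Yau \cite{Yau} asked whether every minimal two-sphere in the ellipsoid
\[
E(a,b,c,d)=\Big\{\frac{x_1^2}{a^2}+\frac{x_2^2}{b^2}+\frac{x_3^2}{c^2}+\frac{x_4^2}{d^2}=1\Big\}\subset\R^4
\]
is planar. Haslhofer--Ketover \cite{HK1} found a nonplanar one for large $a$. Bettiol--Piccione \cite{BP} found arbitrarily many when the ellipsoid has a rotational symmetry. These works leave the following problem.

\begin{problem}\label{prob}
Fix arbitrary $b,c,d>0$ and let $a\to\infty$. Does the number of non-congruent embedded minimal spheres in $E(a,b,c,d)$ tend to infinity? Is every multiple of the section $\{x_1=0\}$ a limit of such spheres? Do the same statements hold for free boundary minimal disks in solid ellipsoids in $\R^3$?
\end{problem}

We answer the three questions affirmatively. Let $K$ be a compact convex body whose boundary is smooth and has positive principal curvatures, and let $K_a=\{(ax_1,x'):(x_1,x')\in K\}$. We treat two cases together:
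\begin{itemize}
\item[(S)] $K\subset\R^4$ and $M_a=\partial K_a$;
\item[(D)] $K\subset\R^3$ and $M_a=K_a$.
\end{itemize}
We write $|\Sigma|$ for area. Let $A$ be the largest area of a section $M_a\cap\{x_1=\text{const}\}$; it does not depend on $a$. Our main result is the following (see Theorem \ref{thm:main} and Proposition \ref{prop:limit}).

\begin{theoremA}
There are constants $c_*,C>0$, depending only on $K$, with the following property. For all large $a$ and every integer
\[
1\le k\le c_*\,\frac{a}{\sqrt{\log a}},
\]
$M_a$ contains an embedded minimal sphere in case \textup{(S)}, or an embedded free boundary minimal disk in case \textup{(D)}, denoted by $\Gamma_k(a)$, with
\[
\big|\,|\Gamma_k(a)|-kA\,\big|\le Ck/a .
\]
These surfaces have distinct areas. If $K$ is an ellipsoid $\{\sum x_i^2/a_i^2\le1\}$, then for fixed $k$ the surfaces $\Gamma_k(a)$ converge as varifolds, when $a\to\infty$, to the section $\{x_1=0\}$ with multiplicity $k$.
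\end{theoremA}

The sphere of \cite{HK1} comes from a two-parameter min-max construction and corresponds to $k=2$. The spheres of \cite{BP} come from a bifurcation analysis of the ordinary differential equation for rotationally invariant surfaces. Their number grows at least linearly in $a$, and all multiplicities occur in the limit. Without rotational symmetry, the best result we know is that of Talipov \cite{Ta}. Using the multiplicity one theorem of Wang--Zhou \cite{WZ1}, it gives three nonplanar spheres for large $a$.

The question whether ellipsoids contain nonplanar free boundary minimal disks goes back to \cite{DHKW}. Such disks were found by Petrides \cite{Pe} in the rotationally symmetric case and by Haslhofer--Ketover \cite{HK2} in all sufficiently long ellipsoids. Schulz \cite{Sc} gave further equivariant examples. Sarnataro--Stryker--Wang--Zhou \cite{SSWZ} proved that every strictly convex body contains three free boundary minimal disks. To our knowledge, it was not known that the number of non-congruent disks is unbounded, even for ellipsoids of revolution.

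\medskip
For spheres in ellipsoids, a reflection allows us to remove the logarithm and to treat every mode of degeneration (see Section \ref{sec:reflection}). Here $E(a,b,c)$ denotes a two-dimensional ellipsoid and $\ind$ the Morse index.

\begin{theoremB}
Let $a>b>c>d$. Then $E(a,b,c,d)$ contains at least
\[
\max\Big\{\ind(\{x_4=0\}),\ \frac{|E(a,b,c)|}{|E(b,c,d)|}\Big\}\ \ge\ \frac a{2c}
\]
pairwise non-congruent embedded minimal spheres. The left-hand side tends to infinity whenever $a/d\to\infty$.
\end{theoremB}

Theorem A uses the min-max theorems of \cite{WZ1,SSWZ} as they are stated there. Theorem B needs a variant, Proposition \ref{prop:restricted}, which we extract from the proof in \cite{WZ1}. We do not know whether the logarithm can be removed for general $K$.

\medskip
The area estimate behind Theorem A also applies to the volume spectrum $\{\omega_j\}$. Wang--Zhou \cite{WZ0} constructed metrics for which $\omega_2$ is realized only with multiplicity two. In dimension three, every multiplicity can be forced (see Section \ref{sec:mult}).

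\begin{theoremC}
For every $k$ there are a smooth metric on $S^3$ and an embedded minimal sphere $\Sigma$ such that, for $1\le j\le k$, we have $\omega_j=j|\Sigma|$. Moreover, $j\Sigma$ is the only sum of disjoint closed embedded minimal surfaces, with positive integer multiplicities, whose total area is $\omega_j$.
\end{theoremC}

\subsection{Difficulties and ideas of the proof}
We describe case (S). Each of the standard methods has a limitation.
\begin{itemize}
\item \emph{Topology of the space of spheres.} It supplies only four min-max values, however long the ellipsoid is.
\item \emph{Almgren--Pitts theory.} It supplies infinitely many minimal surfaces, but does not prescribe their genus.
\item \emph{Reduction to an ODE.} It needs a circle action.
\end{itemize}

Our starting point is the idea with which Wang--Zhou \cite{WZ2} obtained a second minimal sphere in every Riemannian $S^3$. They join $k$ leaves of a foliation by necks placed alternately along two curves. This produces a $k$-cell of embedded spheres with area at most about $kA$, and at most about $(k-1)A$ on its boundary. Opposite faces of the cell bound almost complementary regions. They then run min-max relative to the boundary. Assuming that there is only one minimal sphere, they show that the min-max value is $kA$ and reach a contradiction for large $k$.

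We use such cells to construct minimal spheres. The task is to prove, with no uniqueness assumption, that the relative min-max value exceeds $(k-1)A$. The usual argument of Gromov \cite{Gr} and Guth \cite{Gu} finds a surface that bisects $k$ fixed slabs. The slabs must have a definite length, and the sections shrink as one moves along them. This loses area of order $k^3/a^2$ and works only for $k\ll a^{2/3}$.

We instead let the slabs depend on the surface. They are short where the surface looks like a union of sections, and long where it has wide necks. The Borsuk--Ulam theorem still gives a surface that bisects all of its own slabs. We show that a bisected slab of small length $\lambda$ contains the area of a section plus a surplus of order $\lambda^2/|\log\lambda|$. This may be viewed as a converse to the catenoid estimate of Ketover--Marques--Neves \cite{KMN}. The surplus pays for the shrinking of the sections up to $k\sim a/\sqrt{\log a}$.

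\subsection{Organization}
Section \ref{sec:pre} contains notation and the min-max theorems. Section \ref{sec:family} gives an explicit smooth version of the family of \cite{WZ2} and bounds its area from above. Section \ref{sec:lower} proves the lower bound. Theorems A, B and C are proved in Sections \ref{sec:main}, \ref{sec:reflection} and \ref{sec:mult}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
\begin{itemize}
\item $\mathbb M$ is the unit sphere $S^3\subset\R^4$ in case (S), and the closed unit ball $B^3\subset\R^3$ in case (D). Its first two coordinates are called $z$ and $y$.
\item For $M$ diffeomorphic to $\mathbb M$, $\E$ is the space of pairs $(\Sigma,\Omega)$ with the smooth topology. Here $\Sigma\subset M$ is a smooth embedded sphere in case (S), or a smooth properly embedded disk transverse to $\partial M$ in case (D), and $\Omega$ is one of the two components of $M\setminus\Sigma$. The area of a pair is $|\Sigma|$.
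\item $\E^{<\alpha}$ is the set of pairs with area less than $\alpha$.
\item $\Pk_k\cong S^k$ is the unit sphere in the space of real polynomials $p(z)$ of degree at most $k$, for the Euclidean norm of the coefficients. The polynomials with nonnegative coefficient of $z^k$ form a $k$-cell $\Pk_k^+$, and $\partial\Pk_k^+=\Pk_{k-1}$.
\end{itemize}

\begin{lemma}\label{lem:coordinates}
There is a diffeomorphism $M_a\to\mathbb M$ under which $z$ is an increasing affine function of $x_1$.
\end{lemma}

\begin{proof}
After an affine change of $x_1$, we may assume that $a=1$ and $x_1(K)=[-1,1]$. Let $K^s=(1-s)K+sB$, where $B$ is the unit ball. On each $\partial K^s$ the function $x_1$ has exactly two critical points. They are nondegenerate and have values $\pm1$.

We need a time-dependent vector field $Y$ with $dx_1(Y)=0$ whose normal component along $\partial K^s$ is the normal velocity of $\partial K^s$. Away from the critical points it exists because the normal is not parallel to the $x_1$-axis. Near a critical point $\partial K^s$ is a graph $x_1=\pm(1-q_s(x'))$, and the Morse lemma with parameters, applied to $q_s$, provides $Y$. Patch these fields by a partition of unity. The flow maps $K$ onto $B$ and preserves $x_1$.
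\end{proof}

\subsection{Simon--Smith min-max theory}
Let $D^k$ be a closed $k$-cell and let $\Phi:D^k\to\E$ be continuous. Denote by $[\Phi]$ its homotopy class relative to $\partial D^k$, and put
\[
\mathbf L([\Phi])=\inf_{\Psi\in[\Phi]}\ \max_{x\in D^k}|\Psi(x)|.
\]

\begin{theorem}[\cite{WZ1,SSWZ}]\label{thm:minmax}
Let $M$ be a three-sphere with positive Ricci curvature, or a convex body in $\R^3$ whose boundary is smooth and has positive principal curvatures. If $\mathbf L([\Phi])>\max_{\partial D^k}|\Phi|$, then $\mathbf L([\Phi])$ is the area of an embedded minimal sphere, respectively of an embedded free boundary minimal disk.
\end{theorem}

\begin{proof}
We use the multiplicity one theorems for relative min-max, \cite[Theorem B and \S7]{WZ1} and \cite[Theorem 3.4]{SSWZ}. They give $\mathbf L([\Phi])=\sum m_i|\Gamma_i|$, where the $\Gamma_i$ are disjoint connected embedded minimal surfaces with possibly empty free boundary, and $m_i=1$ whenever $\Gamma_i$ is two-sided and unstable. By the topological bounds in these theorems (see also \cite{FS}), each $\Gamma_i$ is a sphere or a disk.

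In our manifolds all such minimal surfaces are two-sided and unstable, and any two of them intersect \cite{Fr,FL}. Moreover, $\R^3$ contains no closed minimal surface. So the sum has one term, of the stated type and with multiplicity one.
\end{proof}

The next statement is used only for Theorem B. If $\Phi$ takes values in $\E^{<\alpha}$, let $[\Phi]_\alpha$ be its homotopy class relative to $\partial D^k$ inside $\E^{<\alpha}$. Classes restricted by an area bound were used in the Almgren--Pitts setting by Chu--Li \cite{CL}.

\begin{proposition}\label{prop:restricted}
Let $(S^3,g)$ have positive Ricci curvature and let $k\ge0$. If $L=\mathbf L([\Phi]_\alpha)$ is positive and exceeds $|\Phi(x)|$ for all $x\in\partial D^k$, then $L$ is the area of an embedded minimal sphere.
\end{proposition}

\begin{proof}
The proof in \cite{WZ1} replaces the area by prescribed mean curvature functionals $\mathcal A^{\varepsilon h}$ for nearby bumpy metrics. It uses three properties of the homotopy class:
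\begin{enumerate}
\item the min-max values of the perturbed functionals tend to $L$;
\item the class is preserved by the tightening of a minimizing sequence \cite[Theorem 2.7]{WZ1};
\item the class is preserved by the combinatorial deformation of a minimizing sequence \cite[Theorem 3.8 and Lemma 3.10]{WZ1}.
\end{enumerate}
All other steps concern only the resulting almost minimizing sequences.

Keep the class $[\Phi]_\alpha$ fixed, defined by the $g$-area, and note that $L<\alpha$. The perturbed functionals converge to the $g$-area uniformly on $\E^{<\alpha}$. This gives (1). It also shows that, for small perturbations, nearly optimal maps have $g$-area less than $(L+\alpha)/2$. The homotopy in (2) does not increase the functional. The homotopy in (3) increases it, at intermediate times, by an amount that tends to zero along the minimizing sequence. Both homotopies therefore stay in $\E^{<\alpha}$, so (2) and (3) hold. We conclude as in Theorem \ref{thm:minmax}.
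\end{proof}

\section{Construction of the multi-parameter families}\label{sec:family}

In \cite{WZ2} the stack is built from pieces and then smoothed. We write it as a zero set, by perturbing the polynomial sweepouts of \cite{Gu,MN}.

\begin{definition}\label{def:family}
For $p\in\Pk_k$ and $\varepsilon>0$, define a function on $\mathbb M$ by
\[
f_{p,\varepsilon}=\varepsilon y-p(z)\,(1-z^2-y^2),
\]
and let $\Phi_\varepsilon(p)=\big(\{f_{p,\varepsilon}=0\},\{f_{p,\varepsilon}<0\}\big)$.
\end{definition}

For small $\varepsilon$, this surface has a sheet near each simple root of $p$ in $(-1,1)$. Consecutive sheets are joined by necks that run alternately along the two arcs $y=\pm\sqrt{1-z^2}$.

\begin{lemma}\label{lem:family}
$\Phi_\varepsilon$ is a continuous map from $\Pk_k$ to $\E$. If $p_i\to p$ and $\varepsilon_i\to0$, then $\{f_{p_i,\varepsilon_i}<0\}\to\{p(z)>0\}$ in measure.
\end{lemma}

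\begin{proof}
Regard $f=f_{p,\varepsilon}$ as a function on the disk $\{y^2+z^2\le1\}$. For $|z|<1$ put $y=\xi\sqrt{1-z^2}$. The equation $f=0$ becomes
\begin{equation}\label{eq:xi}
\frac{\xi}{1-\xi^2}=\frac{p(z)\sqrt{1-z^2}}{\varepsilon},
\end{equation}
which has exactly one solution $\xi=\xi_{p,\varepsilon}(z)\in(-1,1)$. On the boundary circle, $f=\varepsilon y$ vanishes only at $z=\pm1$. Along the zero set we have $py\ge0$, so $\partial_yf=\varepsilon+2py>0$. Thus the zero set is a smooth arc joining the two poles, and it meets the circle transversally.

The projections of $S^3$, $B^3$ and $\partial B^3$ to this disk are submersions over its interior. At the poles, $\partial_y$ is tangent to all three. So $0$ is a regular value of $f$ on each of them. The fibers over interior points of the arc are circles in case (S) and segments in case (D), and the fibers over its ends are points. Hence the zero set in $\mathbb M$ is a sphere, respectively a disk transverse to the boundary, and it depends smoothly on $p$. The last assertion follows from the formula for $f$.
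\end{proof}

\begin{proposition}\label{prop:upper}
Fix any Riemannian metric on $\mathbb M$, and let $\sigma$ be the largest area of a slice $\{z=\mathrm{const}\}$. For every $k\ge0$,
\[
\limsup_{\varepsilon\to0}\ \max_{p\in\Pk_k}|\Phi_\varepsilon(p)|\le k\sigma .
\]
\end{proposition}

\begin{proof}
Write points of $\mathbb M$ as $(z,\sqrt{1-z^2}\,x)$, where $x$ lies in the unit two-sphere or the unit two-disk. Let $\xi(x)$ be the first coordinate of $x$. Let $J(x,z)\,dx$ be the area element of the slice at height $z$; then $J\le C(1-z^2)$.

Parametrize the surface by $z$ and by a parameter $\varphi$ along the curve $\{\xi(x)=\xi_{p,\varepsilon}(z)\}$. Its area element is at most $|\xi_{p,\varepsilon}'|\,|\partial_\xi\wedge\partial_\varphi|+|\partial_z\wedge\partial_\varphi|$. We have $|\partial_z|\le C(1-z^2)^{-1/2}$, and the curve has length at most $C(1-z^2)^{1/2}(1-\xi_{p,\varepsilon}^2)^{1/2}$ in $\mathbb M$. The area formula gives
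\begin{equation}\label{eq:upper}
|\Phi_\varepsilon(p)|\le\int\sum_{z:\ \xi_{p,\varepsilon}(z)=\xi(x)}J(x,z)\,dx+C\int_{-1}^1\sqrt{1-\xi_{p,\varepsilon}(z)^2}\,dz .
\end{equation}

Let $\varepsilon_i\to0$ and $p_i\to p$ in $\Pk_k$. By \eqref{eq:xi}, $|\xi_{p_i,\varepsilon_i}|\to1$ away from the roots of $p$. So the second integral tends to zero.

For the first integral, fix $x$ with $0<|\xi(x)|<1$. The sum runs over the zeros of $p_i(z)-\delta_i(1-z^2)^{-1/2}$, for some numbers $0\ne\delta_i\to0$. Squaring shows that there are at most $2k+2$ zeros, so the integrand is uniformly bounded. Zeros that tend to $\pm1$ contribute nothing in the limit. The others tend to roots of $p$, and by Rolle's theorem at most $m$ of them tend to a root of multiplicity $m$. By Fatou's lemma, the upper limit of \eqref{eq:upper} is at most the sum of the areas of the slices at the roots of $p$, counted with multiplicity. This is at most $k\sigma$.
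\end{proof}

\section{Area lower bounds}\label{sec:lower}

In this section $S$ is a sphere or a closed disk, with a smooth positive probability measure $m$. We consider a metric $dt^2+\gamma_t$ on $S\times[0,R]$ such that, for some constants $A,c_0>0$:
\begin{itemize}
\item[(H1)] the area element of $\gamma_t$ is $\mathsf A(t)\,dm$, with $\mathsf A(t)\le A$;
\item[(H2)] the relative boundary of every smooth region $U\subset S$ has $\gamma_t$-length at least $c_0\min\{m(U),1-m(U)\}^{1/2}$.
\end{itemize}
For a set $\Omega$ of finite perimeter, let $\Per(\Omega)$ be its perimeter in the interior of $S\times[0,R]$. Its \emph{profile} is the function
\[
\theta_\Omega(t)=m\{x\in S:(x,t)\in\Omega\}.
\]
For any $\theta:[0,R]\to[0,1]$ we put $\beta=\min\{\theta,1-\theta\}$. The essential oscillation on an interval $I$ is denoted by $\osc_I$.

\subsection{A slicing lemma}

\begin{lemma}\label{lem:slice}
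Let $I_1,\dots,I_k\subset[0,R]$ be disjoint open intervals. Let $\psi_j:[0,1]\to[0,1]$ be continuous, and put $P_j(v)=\int_0^v(1-\psi_j^2)$. Then, with $\theta=\theta_\Omega$,
\[
\Per(\Omega)\ge\sum_{j=1}^k\Big(\inf_{I_j}\mathsf A\cdot\osc_{I_j}(P_j\circ\theta)+c_0\int_{I_j}\psi_j(\theta)\sqrt\beta\,dt\Big).
\]
\end{lemma}

\begin{proof}
The right-hand side is lower semicontinuous under $L^1$ convergence of $\theta$. By approximation, we may therefore assume that the relative boundary $\Sigma$ of $\Omega$ is smooth and that $t|_\Sigma$ is a Morse function. Then $\theta$ is continuous. Let $n_t$ be the $\partial_t$-component of the unit normal of $\Sigma$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:calibration}
1\ge(1-\psi^2)\,|n_t|+\psi\sqrt{1-n_t^2}\qquad\text{for all }\psi\in[0,1].
\end{equation}
Take $\psi=\psi_j(\theta(t))$ and integrate over $\Sigma\cap(S\times I_j)$.

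The pullback of $dm$ is a closed two-form that vanishes on $\partial S\times[0,R]$. Stokes' theorem and (H1) give
\[
|\theta(t_2)-\theta(t_1)|\le\int_{\Sigma\cap\{t_1<t<t_2\}}\frac{|n_t|}{\mathsf A(t)}.
\]
So $\theta$ has bounded variation, and the first term of \eqref{eq:calibration} contributes at least
\[
\int_{I_j}\mathsf A(t)\,P_j'(\theta)\,|d\theta|\ge\inf_{I_j}\mathsf A\cdot\osc_{I_j}(P_j\circ\theta).
\]
Since $\sqrt{1-n_t^2}=|\nabla^\Sigma t|$, the coarea formula and (H2) show that the second term contributes at least $c_0\int_{I_j}\psi_j(\theta)\sqrt\beta\,dt$.
\end{proof}

\subsection{Slabs adapted to a surface}
For $s\in(0,1]$ define
\[
\ell(s)=2+\log\frac1s,\qquad r(s)=\Lambda\sqrt s\,\ell(s),\qquad\text{where }\Lambda=\frac{40\,(800A+1)}{c_0}.
\]
The functions $r(s)$ and $s\ell(s)$ are increasing and tend to $0$ as $s\to0$, and $r(1)=2\Lambda$. Since $\ell\ge2$ and $\log400<6$,
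\begin{equation}\label{eq:doubling}
r(400s)\ge4\,r(s)\qquad\text{whenever }400s\le1.
\end{equation}

\begin{proposition}\label{prop:lower}
Let $k\ge1$, $R\ge2\Lambda k$ and $\eta>0$. There is a continuous map $F:L^1([0,R];[0,1])\to\R^k$ with the following properties.
\begin{enumerate}
\item $F(1-\theta)=-F(\theta)$.
\item If $\theta$ is a $\{0,1\}$-valued step function with at most $k-1$ jumps, then $F(\theta)\ne0$.
\item If $F(\theta_\Omega)=0$, then there are $s_1,\dots,s_k\in(0,1]$ such that, with $T=\sum_jr(s_j)$,
\[
\Per(\Omega)\ge k\min_{[0,T]}\mathsf A+\sum_{j=1}^ks_j\ell(s_j)-\eta .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $h\in(0,1/800)$ so small that
\begin{equation}\label{eq:h}
(800A+1)\,s\ell(s)<\eta/k\qquad\text{for all }s\le800h .
\end{equation}
Given $\theta$, define a measure on $[0,R]$ by
\[
d\mu=\frac{dt}{r(\beta(t)+h)}.
\]
Its density lies between $1/(2\Lambda)$ and $1/r(h)$. Hence there are unique points $0=t_0<t_1<\dots<t_k\le R$ such that each interval $I_j=(t_{j-1},t_j)$ has $\mu(I_j)=1$. Set
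\[
F_j(\theta)=\int_{I_j}(2\theta-1)\,d\mu .
\]
The density of $\mu$ depends continuously on $\theta$ in $L^1$, and so do the points $t_j$ and the map $F$. The measure $\mu$ is the same for $\theta$ and $1-\theta$, which gives (1). A step function as in (2) is constant on some $I_j$, and then $F_j(\theta)=\pm1$.

To prove (3), let $\theta=\theta_\Omega$ and assume $F(\theta)=0$. Define $s_j\in(0,1]$ by $r(s_j)=|I_j|$, so that $T=t_k$. We apply Lemma \ref{lem:slice} with
\[
\psi_j(v)^2=\frac{s_j}{s_j+\min\{v,1-v\}} .
\]
Fix $j$ and drop it from the notation.

\medskip\noindent{\bf Step I: the horizontal part.} We claim that
\begin{equation}\label{eq:osc}
\osc_I(P\circ\theta)\ge1-800\,s\ell(s).
\end{equation}
If $400s>1/4$, the right-hand side is negative. So assume $400s\le1/4$. By \eqref{eq:doubling},
\[
\mu\big(I\cap\{\beta+h\ge400s\}\big)\le\frac{|I|}{r(400s)}\le\frac14 .
\]
On the rest of $I$, either $\theta<400s$ or $\theta>1-400s$. If the first alternative held only on a null set, we would get
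\[
0=\int_I(2\theta-1)\,d\mu\ge\frac12\cdot\frac34-\frac14>0 .
\]
So it holds on a set of positive measure, and by symmetry so does the second. Also $\int_0^1\psi^2=2s\log(1+\frac1{2s})\le2s\ell(s)$. Therefore
\[
\osc_I(P\circ\theta)\ge P(1-400s)-P(400s)\ge1-800s-2s\ell(s),
\]
which implies \eqref{eq:osc} because $\ell\ge2$.

\medskip\noindent{\bf Step II: the vertical part.} Suppose that $s\ge800h$. Since $\mu(I)=1$, the set $I\cap\{\beta+h\le s/400\}$ has length at most $r(s/400)\le|I|/4$. On the rest of $I$ we have $\beta\ge s/800$, and so
\[
\psi(\theta)^2\beta=\frac{s\beta}{s+\beta}\ge\frac s{801}.
\]
Using $|I|=\Lambda\sqrt s\,\ell(s)$, we obtain
\begin{equation}\label{eq:vertical}
c_0\int_I\psi(\theta)\sqrt\beta\,dt\ge c_0\cdot\frac34|I|\cdot\frac{\sqrt s}{29}\ge\frac{c_0\Lambda}{40}\,s\ell(s)=(800A+1)\,s\ell(s).
\end{equation}

\medskip
If $s_j\ge800h$, then \eqref{eq:osc} and \eqref{eq:vertical} show that the $j$-th term in Lemma \ref{lem:slice} is at least $\inf_{I_j}\mathsf A+s_j\ell(s_j)$. If $s_j<800h$, then \eqref{eq:osc} and \eqref{eq:h} give the same bound up to an error $\eta/k$. Summing over $j$ proves (3).
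\end{proof}

\section{Relative min-max in stretched convex bodies}\label{sec:main}

In this section $C,C_1,C_2$ denote constants that depend only on $K$.

\subsection{The neck of $M_a$}
Let $S_u=\{x':(u,x')\in M_1\}$. Translate $K$ so that $|S_u|$ attains its maximum $A$ at $u=0$, and put $S=S_0$. There is $u_0>0$ such that for $0\le u\le u_0$ the sections are smooth and
\begin{equation}\label{eq:sections}
A-C_1u^2\le|S_u|\le A .
\end{equation}
Let $m$ be the normalized area measure of $S$. By Moser's argument \cite{Mo}, with a Neumann condition in case (D), there is a smooth family of diffeomorphisms $X_u:S\to S_u$ that pull back the area element to $|S_u|\,dm$. Let $\bar\gamma_u$ be the pullback of the metric of $S_u$. These metrics form a compact family, so they satisfy the relative isoperimetric inequality (H2) with a single constant $c_0$. This fixes $\Lambda$.

Parametrize a part of $M_a$ by $(x,t)\mapsto(t,X_{t/a}(x))$, for $0\le t\le u_0a$. The induced metric $g_a$ satisfies
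\begin{equation}\label{eq:compare}
g_a\ge(1-C/a)\,\big(dt^2+\bar\gamma_{t/a}\big).
\end{equation}
The metric $dt^2+\bar\gamma_{t/a}$ satisfies (H1) and (H2), with $\mathsf A(t)=|S_{t/a}|$. Choose $c_*>0$ with $C_1\Lambda^2c_*^2\le\frac12$.

\begin{lemma}\label{lem:barrier}
Let $a$ be large and $1\le k\le c_*a/\sqrt{\log a}$. Let $F$ be the map of Proposition \ref{prop:lower} for $R=u_0a$ and $\eta=1/a$. If $(\Sigma,\Omega)\in\E$ and $F(\theta_\Omega)=0$, then
\[
|\Sigma|\ge kA-C_2k/a .
\]
\end{lemma}

\begin{proof}
For large $a$ we have $R\ge2\Lambda k$, so the proposition applies. Put $\ell_j=\ell(s_j)$. By the Cauchy--Schwarz inequality, $T^2\le k\Lambda^2\sum_js_j\ell_j^2$. Hence \eqref{eq:sections} gives
\[
k\min_{[0,T]}\mathsf A\ge kA-\frac{C_1\Lambda^2k^2}{a^2}\sum_js_j\ell_j^2\ge kA-\frac1{2\log a}\sum_js_j\ell_j^2 .
\]
Therefore
\[
\Per(\Omega)\ge kA+\sum_{j=1}^ks_j\ell_j\Big(1-\frac{\ell_j}{2\log a}\Big)-\frac1a .
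\]
A term of the sum is negative only if $\ell_j>2\log a$. In that case its absolute value is at most
\[
s_j\ell_j^2=e^{2-\ell_j}\ell_j^2\le Ce^{-\ell_j/2}\le C/a .
\]
So $\Per(\Omega)\ge kA-Ck/a$, and the lemma follows from \eqref{eq:compare}.
\end{proof}

\subsection{Main result}
We may assume that $C_2\ge1$.

\begin{theorem}\label{thm:main}
For large $a$ and $1\le k\le c_*a/\sqrt{\log a}$, $M_a$ contains an embedded minimal sphere, respectively an embedded free boundary minimal disk, $\Gamma_k(a)$ with
\[
\big|\,|\Gamma_k(a)|-kA\,\big|\le C_2k/a<A/2 .
\]
In particular, these surfaces have distinct areas.
\end{theorem}

\begin{proof}
Since $k/a\le c_*/\sqrt{\log a}$, we have $C_2k/a<A/2$ for large $a$. Fix $a$ and $k$, identify $M_a$ with $\mathbb M$ by Lemma \ref{lem:coordinates}, and take $F$ as in Lemma \ref{lem:barrier}. We regard $F$ as a continuous map on $\E$. By Proposition \ref{prop:upper}, for small $\varepsilon$,
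\begin{equation}\label{eq:twolevels}
\max_{\Pk_k^+}|\Phi_\varepsilon|\le kA+\frac1a,\qquad\max_{\partial\Pk_k^+}|\Phi_\varepsilon|\le(k-1)A+\frac1a .
\end{equation}

By Lemma \ref{lem:family}, as $\varepsilon\to0$ the maps $F\circ\Phi_\varepsilon$ converge uniformly on $\partial\Pk_k^+=\Pk_{k-1}$ to the continuous map
\[
G(p)=F\big(\theta_{\{p(z)>0\}}\big).
\]
By parts (1) and (2) of Proposition \ref{prop:lower}, $G$ is an odd map from $\Pk_{k-1}\cong S^{k-1}$ to $\R^k\setminus\{0\}$. By the Borsuk--Ulam theorem, it has no extension $\Pk_k^+\to\R^k\setminus\{0\}$. For small $\varepsilon$, the map $F\circ\Phi_\varepsilon|_{\Pk_{k-1}}$ is homotopic to $G$ in $\R^k\setminus\{0\}$, so it has no such extension either.

Fix such an $\varepsilon$ and let $\Phi=\Phi_\varepsilon|_{\Pk_k^+}$. For every $\Psi\in[\Phi]$, the map $F\circ\Psi$ has a zero. Lemma \ref{lem:barrier} and \eqref{eq:twolevels} give
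\[
\max_{\partial\Pk_k^+}|\Phi|<kA-\frac{C_2k}a\le\mathbf L([\Phi])\le kA+\frac1a .
\]
Theorem \ref{thm:minmax} now provides $\Gamma_k(a)$.
\end{proof}

The next proposition completes the proof of Theorem A.

\begin{proposition}\label{prop:limit}
Let $K=\{\sum x_i^2/a_i^2\le1\}$ and fix $k$. Then $\Gamma_k(a)$ converges as a varifold to $k\,(S\times\{0\})$ when $a\to\infty$.
\end{proposition}

\begin{proof}
The manifolds $M_a$ converge smoothly on compact sets to the product $S\times\R$. The section $\{x_1=0\}$ is minimal, with free boundary in case (D), so it meets $\Gamma_k(a)$ by \cite{Fr,FL}. The surfaces $\Gamma_k(a)$ are connected and have bounded area. By the monotonicity formula, they stay in a fixed bounded region.

Let $V$ be a subsequential limit. It has mass $kA$, and it is stationary for vector fields tangent to $\partial S\times\R$. Monotonicity gives $\|V\|(B_\rho(q))\ge\kappa\rho^2$ for all $q$ in the support and all small $\rho$, with a fixed $\kappa>0$. It also gives Hausdorff convergence of the supports. So the support of $V$ is compact, connected, and meets $S\times\{0\}$.

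Testing with $t\partial_t$ shows that $V$-almost every plane is horizontal. Testing with $\phi(t)Y(x)$, where $Y$ is a vector field on $S$ tangent to $\partial S$, then gives $\int\phi\,\operatorname{div}_SY\,d\|V\|=0$. Every smooth function on $S$ with mean zero is such a divergence. Hence $\|V\|=m\times\nu$ for a finite measure $\nu$ on $\R$. By the density bound, every point in the support of $\nu$ is an atom whose mass is bounded below. So this support is finite, and by connectedness it is $\{0\}$.
\end{proof}

\section{Metrics with a reflection}\label{sec:reflection}

We now work in case (S). Let $\iota$ be the reflection $y\mapsto-y$ of $S^3$, with mirror $\Pi=\{y=0\}$. Define an involution of $\E$ by
\[
\mathcal T(\Sigma,\Omega)=\big(\iota\Sigma,\ \iota(S^3\setminus\overline\Omega)\big).
\]
Since $f_{-p,\varepsilon}\circ\iota=-f_{p,\varepsilon}$, we have
\begin{equation}\label{eq:equivariant}
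\Phi_\varepsilon(-p)=\mathcal T\Phi_\varepsilon(p).
\end{equation}
Thus the approximate symmetry of the stack becomes exact after a reflection. This leads to a count in the spirit of Clark's theorem for even functionals \cite{Cl}.

\begin{theorem}\label{thm:reflection}
Let $g$ be an $\iota$-invariant metric on $S^3$ with positive Ricci curvature. Let $\sigma$ be the largest area of a slice $\{z=\mathrm{const}\}$, and put $N=\max\{\ind(\Pi),\lceil|\Pi|/\sigma\rceil\}$. Then $(S^3,g)$ contains either infinitely many embedded minimal spheres, or $N$ of them with distinct areas.
\end{theorem}

\begin{proof}
Assume that there are only finitely many, and put $k=N-1$. The mirror is totally geodesic, so we may assume $k\ge1$.

A \emph{$j$-family} consists of a finite simplicial complex $X$ with a free simplicial involution, and an equivariant continuous map $X\to(\E,\mathcal T)$. We require that every odd continuous map $X\to\R^j$ have a zero. For an $\iota$-invariant metric $g'$, let $d_j(g')$ be the infimum of the largest $g'$-area over all $j$-families. Then $d_j\le d_{j+1}$. Every $1$-family contains a surface that bisects the volume, so $d_1>0$.

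\medskip\noindent{\bf Step I: $d_k(g)<|\Pi|$.}
If $k\sigma<|\Pi|$, this follows from \eqref{eq:equivariant}, Proposition \ref{prop:upper} and the Borsuk--Ulam theorem. Otherwise $k+1=\ind(\Pi)$. Let $v$ range over a small sphere $S^k$ in the sum of the negative eigenspaces of the second variation of $\Pi$. The normal graphs of these functions, each with the region below it, form a $k$-family of area less than $|\Pi|$.

\medskip\noindent{\bf Step II: if $g'$ has positive Ricci curvature, then $d_j(g')$ is the area of an embedded $g'$-minimal sphere.}
The set of such areas is closed \cite{CS}. If the claim fails, choose $0<\alpha_0<d_j(g')<\alpha$ such that $[\alpha_0,\alpha]$ contains none of them. By Proposition \ref{prop:restricted}, for $i\ge0$ every map $(D^i,\partial D^i)\to(\E^{<\alpha},\E^{<\alpha_0})$ is homotopic in $\E^{<\alpha}$, relative to $\partial D^i$, to a map into $\E^{<\alpha_0}$.

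Take a $j$-family $X\to\E^{<\alpha}$. We deform it into $\E^{<\alpha_0}$ by induction over the skeleta of $X$. The simplices come in pairs exchanged by the involution. On one simplex of each pair we use the homotopy just found, and on the other its image under $\mathcal T$. We extend these homotopies equivariantly to $X$ by the homotopy extension property. The result is a $j$-family of area less than $\alpha_0$, a contradiction.

\medskip\noindent{\bf Step III: $d_j(g)<d_{j+1}(g)$ for $j<k$.}
We perturb the metric, as Irie--Marques--Neves do in \cite{IMN}. By unique continuation, no minimal sphere of area less than $|\Pi|$ contains an open subset of $\Pi$. So there is a small geodesic ball $B$, centered on $\Pi$, such that the closure of $2B$ misses all these spheres. Take an $\iota$-invariant function $\phi\ge0$, supported in $2B$ and equal to $1$ on $B$. Put $g_s=(1-s\phi)g$. For small $s\ge0$ this metric has positive Ricci curvature.

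Let $s\to0$. By \cite{Wh}, embedded $g_s$-minimal spheres of area at most $d_k(g)$ subconverge smoothly to an embedded $g$-minimal sphere, since higher multiplicity would force a stable limit. By Step I the limit misses the closure of $2B$. So for small $s$ all these spheres miss $2B$, and they are $g$-minimal with the same area. By Step II, the continuous function $s\mapsto d_j(g_s)\le d_k(g)$ takes values in a finite set. Hence $d_j(g_s)=d_j(g)$ for small $s$.

Let $X\to\E$ be a $(j+1)$-family. The function $G=\vol(\Omega\cap B)-\frac12\vol(B)$ is odd on $X$. After subdivision, there is an invariant subcomplex $Y\supset G^{-1}(0)$ on which $|G|\le\frac14\vol(B)$. If an odd map $Y\to\R^j$ had no zero, we could extend it to an odd map on $X$ and append $G$. This would give an odd map $X\to\R^{j+1}$ with no zero. So $Y$ carries a $j$-family.

By the relative isoperimetric inequality, every surface in this family has area at least $\kappa=\kappa(B)>0$ inside $B$. Therefore, for small $s>0$,
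\[
d_j(g)=d_j(g_s)\le d_{j+1}(g)-\kappa s .
\]

\medskip
The numbers $d_1(g)<\dots<d_k(g)<|\Pi|$ are the required $N$ areas.
\end{proof}

\begin{proof}[Proof of Theorem B]
Apply Theorem \ref{thm:reflection} with $z=x_1/a$ and $y=x_4/d$. Then $\Pi=E(a,b,c)$ and $\sigma=|E(b,c,d)|$. The ellipsoid has finitely many symmetries, so both alternatives give at least $N$ non-congruent spheres. Since $|\Pi|\ge2\pi ab$ and $\sigma\le4\pi bc$, we have $N\ge a/(2c)$.

It remains to consider sequences with $a/d\to\infty$ and $a/c$ bounded. Rescale so that $a=1$. Then $d\to0$, and $\Pi$ stays in a compact family of ellipsoids. By the Gauss equation, the Jacobi operator of $\Pi$ is $\Delta+\varrho H/d^2$, where $\varrho>0$ and $H>0$ are the support function and the mean curvature of $\Pi\subset\R^3$. The potential tends to infinity uniformly, so $\ind(\Pi)\to\infty$.
\end{proof}

\section{Min-max surfaces with high multiplicity}\label{sec:mult}

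Let $\lambda$ generate the first mod $2$ cohomology of the space of mod $2$ two-cycles in $S^3$. A $j$-sweepout is a family of cycles, with no concentration of mass, on which $\lambda^j\ne0$. The width $\omega_j$ is the infimum of the largest mass over all $j$-sweepouts; see \cite{MN}.

\begin{proof}[Proof of Theorem C]
Let $\gamma$ be the round metric on $S^2$, of area $A=4\pi$. Take a smooth rotationally symmetric metric $g=dt^2+w(t)\gamma$ on $S^3$ with
\[
w(t)=1-t^4/a^4\quad\text{for }|t|\le a/2,\qquad w(t)<1\quad\text{for }t\ne0 .
\]
Let $\Sigma=\{t=0\}$. Hypotheses (H1) and (H2) hold on $[0,a/2]$, with $c_0$ independent of $a$.

\medskip\noindent{\bf Step I: the widths.}
Let $j\le k$, $a\ge4\Lambda k$ and $\eta>0$. Take $F$ from Proposition \ref{prop:lower}, with $j$ slabs. On any $j$-sweepout, the odd map $\Omega\mapsto F(\theta_\Omega)$ defines a section of a bundle whose top Stiefel--Whitney class is $\lambda^j\ne0$. So it has a zero. At this zero the mass is at least
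\[
jA-\frac{jA\,T^4}{a^4}+\sum_{i=1}^js_i\ell(s_i)-\eta .
\]
Since $s\ell(s)^3$ is bounded on $(0,1]$,
\[
T^4\le j^3\Lambda^4\sum_is_i^2\ell(s_i)^4\le Cj^3\sum_is_i\ell(s_i).
\]
Fix $a$ so large that $CAk^4\le a^4$. Letting $\eta\to0$ gives $\omega_j(g)\ge jA$.

For $\tau\in(0,1)$ put $g_\tau=(1+\tau(1-w))\,g$. The sphere $\Sigma$ is $g_\tau$-minimal with area $A$. Since $g_\tau\ge g$, we have $\omega_j(g_\tau)\ge jA$. Every slice has $g_\tau$-area at most $(2-w)wA\le A$. So the $j$-sweepout by the cycles $\partial\{p(t)>0\}$, where $p\ne0$ has degree at most $j$, gives $\omega_j(g_\tau)\le jA$. Thus $\omega_j(g_\tau)=jA$ for all $\tau$ and all $j\le k$.

\medskip\noindent{\bf Step II: excluding other surfaces.}
Consider a value $\tau_0$ and a sum $V=\sum m_i\Gamma_i$ of disjoint closed embedded $g_{\tau_0}$-minimal surfaces. Suppose that $V$ has total area $jA$ and is not a multiple of $\Sigma$. By Lyapunov--Schmidt reduction, the $g_\tau$-minimal sums that are smoothly close to $V$, with the same multiplicities and with $\tau$ near $\tau_0$, correspond to the critical points of $v\mapsto\mathcal A(v,\tau)$. Here $v$ ranges over a finite-dimensional ball, and the total area $\mathcal A$ is smooth in $(v,\tau)$. At $(V,\tau_0)$,
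\[
\partial_\tau\mathcal A=\sum_im_i\int_{\Gamma_i}(1-w)\,d\mathcal H^2_g>0 .
\]
So $\{\mathcal A=jA\}$ is locally a smooth graph $\tau=\tau(v)$. The minimal sums on this graph are critical points of the function $\tau(v)$. By Sard's theorem, the corresponding values of $\tau$ form a null set.

The space of all such pairs $(V,\tau_0)$ is second countable in the smooth topology, so countably many of these neighborhoods cover it. Hence for almost every $\tau$ there is no such $V$, for any $j\le k$. For these $\tau$, the metric $g_\tau$ has the required properties.
\end{proof}

\begin{thebibliography}{DHKW}

\bibitem[BP]{BP} R. G. Bettiol and P. Piccione, \emph{Nonplanar minimal spheres in ellipsoids of revolution}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2024).

\bibitem[CS]{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985), 387--394.

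\bibitem[CL]{CL} A. C.-P. Chu and Y. Li, \emph{A strong multiplicity one theorem in min-max theory}, preprint (2023).

\bibitem[Cl]{Cl} D. C. Clark, \emph{A variant of the Lusternik--Schnirelman theory}, Indiana Univ. Math. J. \textbf{22} (1972), 65--74.

\bibitem[DHKW]{DHKW} U. Dierkes, S. Hildebrandt, A. K\"uster and O. Wohlrab, \emph{Minimal surfaces I}, Springer, 1992.

\bibitem[Fr]{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. \textbf{83} (1966), 68--73.

\bibitem[FS]{FS} G. Franz and M. B. Schulz, \emph{Topological control for min-max free boundary minimal surfaces}, arXiv:2307.00941.

\bibitem[FL]{FL} A. Fraser and M. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. \textbf{96} (2014), 183--200.

\bibitem[Gr]{Gr} M. Gromov, \emph{Dimension, nonlinear spectra and width}, Lecture Notes in Math. 1317, Springer, 1988, 132--184.

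\bibitem[Gu]{Gu} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009), 1917--1987.

\bibitem[HK1]{HK1} R. Haslhofer and D. Ketover, \emph{Minimal 2-spheres in 3-spheres}, Duke Math. J. \textbf{168} (2019), 1929--1975.

\bibitem[HK2]{HK2} R. Haslhofer and D. Ketover, \emph{Free boundary minimal disks in convex balls}, arXiv:2307.01828.

\bibitem[IMN]{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018), 963--972.

\bibitem[KMN]{KMN} D. Ketover, F. C. Marques and A. Neves, \emph{The catenoid estimate and its geometric applications}, J. Differential Geom. \textbf{115} (2020), 1--26.

\bibitem[MN]{MN} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. \textbf{209} (2017), 577--616.

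\bibitem[Mo]{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem[Pe]{Pe} R. Petrides, \emph{Non planar free boundary minimal disks into ellipsoids}, preprint (2023).

\bibitem[SSWZ]{SSWZ} L. Sarnataro, D. Stryker, Z. Wang and X. Zhou, \emph{Existence of free boundary minimal disks in convex regions}, arXiv:2606.02396.

\bibitem[Sc]{Sc} M. B. Schulz, \emph{Equivariant free boundary minimal discs and annuli in ellipsoids}, preprint (2024).

\bibitem[Ta]{Ta} T. Talipov, \emph{Minimal spheres and scalar curvature}, arXiv:2605.21607.

\bibitem[WZ1]{WZ0} Z. Wang and X. Zhou, \emph{Min-max minimal hypersurfaces with higher multiplicity}, J. Differential Geom. \textbf{129} (2025), 225--260.

\bibitem[WZ2]{WZ1} Z. Wang and X. Zhou, \emph{Existence of four minimal spheres in $S^3$ with a bumpy metric}, arXiv:2305.08755.

\bibitem[WZ3]{WZ2} Z. Wang and X. Zhou, \emph{Existence of two embedded minimal spheres in $S^3$ with an arbitrary metric}, arXiv:2607.08631.

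\bibitem[Wh]{Wh} B. White, \emph{On the compactness theorem for embedded minimal surfaces in 3-manifolds with locally bounded area and genus}, arXiv:1503.02190.

\bibitem[Yau]{Yau} S.-T. Yau, \emph{Nonlinear analysis in geometry}, Enseign. Math. \textbf{33} (1987), 109--158.

\end{thebibliography}

\end{document}
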